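\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{para}[theorem]{}

\newcommand{\R}{\mathbf R}
\newcommand{\bP}{\mathbf P}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\hm}{\hat\mu}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sh}{\mathsf h}
\newcommand{\sn}{\mathsf n}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sK}{\mathsf K}
\newcommand{\weight}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}

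\title{Smooth rectifiability of the Brakke flow\\ outside a set of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The space-time support of a $k$-dimensional integral Brakke flow, of any multiplicity and codimension, is shown to be covered by countably many $C^\infty$ graphs and an exceptional set. This set has parabolic dimension at most $k+1$, and it meets every time slice in dimension at most $k-1$. At all other points the support has contact of infinite order with one of the graphs, and the tangent flow is unique and planar. For these conclusions both dimension bounds are sharp.

We also give a Brakke flow whose space-time singular set has positive measure. Hence contact of infinite order cannot be improved to local smoothness, even almost everywhere.
\end{abstract}

\begin{tabular}{ l p{9cm} }
\textbf{MSC 2020} & 53E10, 49Q20, 28A75 \\
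\textbf{Keywords} & Brakke flow, smooth rectifiability, higher multiplicity, uniqueness of tangent flows
\end{tabular}

\bigskip

Fix integers $1\le k<n$, an open interval $J$ and an open set $U\subset\R^n$. Let $\{\mu(t):t\in J\}$ be a $k$-dimensional Brakke flow over $J\times U$, with space-time measure $\|V\|=\mu(t)\,dt$. All Brakke flows in this paper are integral. Liu and Workman \cite{LW} proved that parabolic Lipschitz graphs cover $\spt\|V\|$ up to a set of $(k+2)$-dimensional parabolic measure zero. We replace the Lipschitz graphs by smooth ones, lower the dimension of the exceptional set by one, and obtain a statement at every time.

By a \emph{smooth graph} we mean a set $\{(t,x+g(t,x)):t\in\R,\ x\in T\}$, where $T\in\mathbf G(n,k)$ and $g:\R\times T\to T^\perp$ is of class $C^\infty$. For $E\subset\R\times\R^n$ we write $E_t=\{z:(t,z)\in E\}$. The parabolic distance is denoted by $\|a-b\|$.

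\begin{introTheorem}\label{thm:A}
For every $k$-dimensional Brakke flow over $J\times U$ there are a set $\Sigma\subset\spt\|V\|$ and smooth graphs $\Gamma^1,\Gamma^2,\dots$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Sigma$ has parabolic Hausdorff dimension at most $k+1$. For every $t\in J$, the set $\Sigma_t$ has Hausdorff dimension at most $k-1$.
\item Every $a\in\spt\|V\|\setminus\Sigma$ lies in a graph $\Gamma^j$ such that, for every $l$,
\[ \dist(b,\Gamma^j)=O(\|b-a\|^l)\quad\text{as } b\to a,\ b\in\spt\|V\|. \]
The normal velocity and the mean curvature of $\Gamma^j$ agree to infinite order at $a$.
\end{enumerate}
\end{introTheorem}

In \cite{LW} it is also shown that the tangent flow is a unique static plane at $\|V\|$ almost every point. The next theorem gives this outside a set of dimension at most $k+1$. As in \cite{LW}, tangent flows are regarded as space-time measures, and $\Theta$ is the Gaussian density.

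\begin{introTheorem}\label{thm:B}
The set $\Sigma$ can be chosen so that the following also hold.
\begin{enumerate}[label=(\roman*)]
\item At every $a\in\spt\|V\|\setminus\Sigma$ the tangent flow is unique. It is a fixed plane, with integer multiplicity $\Theta(V,a)$ for negative times and constant integer multiplicity $Q'\le\Theta(V,a)$ for positive times.
\item Outside a further set of parabolic dimension at most $k$, the tangent flow at $a=(t,z)$ is static and $\Theta(V,a)=\boldsymbol\Theta^k(\mu(t),z)$.
\item For every $t\in J$,
\[ \lim_{s\uparrow t}\mu(s)=\Theta(V,t,\cdot)\,\mathscr H^k\weight(\spt\|V\|)_t , \]
and this measure is the weight of a $C^\infty$ rectifiable integral varifold.
\end{enumerate}
\end{introTheorem}

Two static planes crossing along a $(k-1)$-plane show that neither bound in \textbf{Theorem \ref{thm:A}}(i) can be lowered. Nor can (ii) be upgraded to regularity.

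\begin{introTheorem}\label{thm:C}
For all $1\le k<n$ there are a Brakke flow over some $J\times U$, and a set $Z\subset\spt\|V\|$ with $\|V\|(Z)>0$, such that $\spt\|V\|$ does not coincide with a smooth graph near any point of $Z$.
\end{introTheorem}

The example is local, and it is a sum of two smooth flows. We do not settle whether the individual time slices of a Brakke flow are almost everywhere regular.

We now compare with earlier work. Almost everywhere regularity is known under a unit density hypothesis \cite{Bra,KT}. Without it, White's stratification \cite{Whi} yields \emph{some} planar tangent flow outside a set of dimension $k+1$, but not its uniqueness. Menne's theorem \cite{Men} shows that almost every time slice is $C^2$ rectifiable. For stationary varifolds, $C^\infty$ rectifiability is due to Brena, De Lellis and Franceschini \cite{BDF}. Two recent preprints of OpenAI \cite{OA1,OA2} show that the singular set of a stationary integral varifold is null, and indeed has dimension at most $k-1$. For static flows this is stronger than \textbf{Theorem \ref{thm:A}}. By \textbf{Theorem \ref{thm:C}}, its direct space-time analogue is false.

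The proof of \textbf{Theorem \ref{thm:A}} runs as follows. At a point without contact of infinite order, the distance to the best polynomial graph satisfies a doubling condition at most scales. At such scales, if the flow is nearly planar, we blow up this distance. The limit is a nonzero scalar function with a monotone frequency, in the spirit of Almgren and of Poon \cite{Poon}. So it is nearly homogeneous at most scales. A homogeneous limit cannot be invariant in $k$ spatial directions, and a covering argument as in \cite{CHN} gives both dimension bounds.

Monotonicity of the frequency rests on a one-sided inequality: to leading order, the mass excess is at most half the tilt excess. For stationary varifolds, this \emph{signed excess} inequality and its use in a frequency argument over a curved reference surface are due to \cite{OA1,OA2}. Those results do not apply to a time slice of a flow, whose mean curvature is only square integrable. We give a different proof that covers this case, although it gives no rate. It combines an entropy estimate for the heat equation (\ref{lem:entropy}) with a two-point identity modelled on the interaction Morawetz estimates of \cite{CKSTT}. The other main input is Huisken's formula relative to a moving graph, which yields an inequality of Hardt--Simon type \cite{HS} with the exact constant.

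Section \ref{sec:prelim} contains background and three lemmas on measures. Section \ref{sec:graph} rewrites the flow relative to a smooth graph. Section \ref{sec:signed} proves the signed excess inequality, and section \ref{sec:blowup} studies the blow-ups. \textbf{Theorems \ref{thm:A}} and \textbf{\ref{thm:B}} are proved in section \ref{sec:main}, and \textbf{Theorem \ref{thm:C}} in section \ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

\begin{para}[Space-time]
For $a=(t_a,z_a)$ put $\|a\|=\max\{|t_a|^{1/2},|z_a|\}$. Balls, Lipschitz constants and dimensions in space-time refer to $\|a-b\|$. We write
\[ \bP(a,r)=\{b:\|b-a\|\le r,\ t_b\le t_a\},\qquad \bP_r=\bP(0,r),\qquad \tau=-t . \]
Balls in $\R^k$ are $B_r(x)$ and $B_r=B_r(0)$; balls in $\R^n$ are $\mathbf B(z,r)$. The symbols $D$ and $\nabla$ denote spatial derivatives. Planes are identified with their orthogonal projections, and $\R^k$ with $\R^k\times\{0\}$.

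Weak convergence of Radon measures on $(-\infty,0)\times\R^n$ is metrised by $\mathbf d(\lambda,\lambda')=\sum_j2^{-j}\min\{1,|\lambda(\phi_j)-\lambda'(\phi_j)|\}$, for suitable test functions $\phi_j$. A measure on $\{t<t_a\}$ is \emph{homogeneous about $a$, with exponent $\alpha$}, if parabolic dilation about $a$ by any $r>0$ multiplies the measure of each set by $r^\alpha$.
\end{para}

\begin{para}[Graphs]
A smooth map $g$ from a subset of $\R\times T$ to $T^\perp$ is also regarded as the function $g(t,Tz)$ of $(t,z)$. Let $P_g(t,z)$ be the tangent plane of the graph of $g(t,\cdot)$ at the point above $Tz$. Put
\[ w_g=T^\perp z-g,\qquad \mathcal Dg=\partial_tg-P_g\bullet D^2g . \]
Then $P_g^\perp\mathcal Dg$ is the normal velocity of the graph minus its mean curvature. We let $\mathcal P_N(T)$ be the space of polynomial maps $\R\times T\to T^\perp$ of degree at most $N$, where $t$ has degree two.
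\end{para}

\subsection{Brakke Flow}

The facts in this subsection are standard; see \cite{Eck,Ilm,Ton}, and \cite{LW} for the space-time formulation. We write $V$ for the space-time-Grassmann measure of the flow, with variables $(t,z,S)$, and $V^{a;r}$ for its parabolic rescaling about $a$ at scale $r$. The static flow of a plane $T$ is $v(T)$. We put $L_Su=\partial_tu-S\bullet D^2u$.

\begin{para}\label{p:brakke}
For almost every $t$, $\mu(t)$ is the weight of an integral varifold with mean curvature $h$, so that
\begin{equation}\label{eq:fv}
\textstyle\int S\bullet DX+h\cdot X\,d\mu(t)=0\quad\text{for }X\in C^1_c .
\end{equation}
We have $h\in L^2_{\rm loc}(\|V\|)$, and $Sh=0$ by \cite[5.8]{Bra}. For $0\le\varphi\in C^2_c(J\times U)$,
\begin{equation}\label{eq:brakke}
\textstyle 0\le\int\partial_t\varphi+h\cdot\nabla\varphi-|h|^2\varphi\,dV=\int L_S\varphi-|h|^2\varphi\,dV .
\end{equation}
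Only the values of $\varphi$ near $\spt\|V\|$ matter. For $0\le\phi\in C_c^2(U)$, the function $\mu(t)(\phi)-Ct$ is locally nonincreasing, where $C$ depends on $\phi$ and a local mass bound.
\end{para}

\begin{para}[Monotonicity]\label{p:mono}
Let $\Phi_a$ be the $k$-dimensional backwards heat kernel centred at $a$. For $u\ge0$ of class $C^2$ with compact spatial support, Huisken's formula gives $\frac d{dt}\int u\Phi_a\,d\mu(t)\le\int\Phi_aL_Su\,d\mu(t)$. As $t\uparrow t_a$, the integral $\int u\Phi_a\,d\mu(t)$ tends to $u(a)\Theta(V,a)$. On $\spt\|V\|$ we have $\Theta\ge1$. Near any compact subset of $J\times U$ there is $\Lambda$ such that, for small $r$,
\begin{equation}\label{eq:density}
\mu(t)(\mathbf B(z,r))\le\Lambda r^k,\qquad \|V\|(\bP(a,r))\ge c(n,k)\,r^{k+2}\quad(a\in\spt\|V\|).
\end{equation}
If $u\ge0$ and $L_Su\le0$ on $\bP(a,r)$, with $a\in\spt\|V\|$, then
\begin{equation}\label{eq:mv}
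\textstyle u(a)\le Cr^{-k-2}\int_{\bP(a,r)}u\,d\|V\| .
\end{equation}
This is \cite[4.25]{Eck}, with the exponent lowered from $2$ to $1$ by the usual absorption argument.
\end{para}

\begin{para}[Limits]\label{p:limits}
Brakke flows with locally bounded mass subconverge to a Brakke flow. Convergence of $\|V_i\|$ is equivalent to convergence of $V_i$ \cite[Theorem 3]{LW}. Under this convergence $\Theta$ is upper semicontinuous, and by \eqref{eq:density} the supports converge.

For $a$ in a fixed compact set and small $r$, let $\Theta(a,r)$ be the Gaussian integral about $a$ at time $t_a-r^2$, localised by Ecker's cutoff \cite[4.17]{Eck}. It is bounded, nondecreasing in $r$, and tends to $\Theta(V,a)$ as $r\downarrow0$. Call $r$ \emph{$\eta$-pinched at $a$} if $r\le\eta^2$ and $\Theta(a,r/\eta)-\Theta(a,\eta r)\le\eta$. Suppose $r_i$ is $\eta_i$-pinched at $a_i$, with $\eta_i\to0$. Then every limit of $V^{a_i;r_i}$ is, on $\{t<0\}$, homogeneous about $0$. There it satisfies $h=-S^\perp z/2\tau$ and has Gaussian integral $\lim\Theta(a_i,r_i)$.
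\end{para}

\subsection{Three Lemmas on Measures}

The first lemma is the usual cone splitting principle.

\begin{lemma}\label{lem:split}
Let $\lambda_0,\lambda_1$ be homogeneous about $a_0,a_1$ respectively, and equal on their common domain. Then $\lambda_0$ is invariant under translations in the direction $z_{a_1}-z_{a_0}$.
\end{lemma}

\begin{proof}
Let $a_0=0$ and $a_1=(t_1,z_1)$. Subtracting the two Euler equations gives $2t_1\partial_t\lambda_0+z_1\cdot\nabla\lambda_0=c\lambda_0$ on the common domain. Dilating, we get $2r^{-2}t_1\partial_t\lambda_0+r^{-1}z_1\cdot\nabla\lambda_0=c\lambda_0$ near any given point of $\{t<0\}$, for all large $r$. So each term vanishes.
\end{proof}

The second is a quantitative constancy lemma. Its proof is taken from \cite[Lemmas 2.4, 2.5]{OA1}. We write $(\Div F)_j=\sum_l\partial_lF_{lj}$.

\begin{lemma}\label{lem:const}
Let $\sn:B_4\to\{0,1,2,\dots\}$ satisfy $\int\sn\le\Lambda$ and $\nabla\sn=\Div F+b$, where $F,b$ are measures. Then for some integer $j$,
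\[ \textstyle\int_{B_1}|\sn-j|\le C(k,\Lambda)\,(|F|+|b|)(B_4). \]
\end{lemma}

\begin{proof}
We may assume that $\eps=(|F|+|b|)(B_4)$ is small and positive. Mollify the equation, and let $\chi$ be a cutoff equal to one on $B_3$. Let $u$ be the Newtonian potential with $\Delta u=\Div\Div(\chi F)+\Div(\chi b)$. The Calder\'on--Zygmund estimate gives $|B_3\cap\{|u|>s\}|\le C\eps/s$. Also $|\int u\phi|\le C(\phi)\eps$ for test functions $\phi$. The function $\sn-u$ is harmonic on $B_3$. By the mean value property and the equation for $\nabla\sn$, its gradient is $O(\eps)$ on $B_2$. Removing the mollification, we obtain $c\in\R$ with
\[ \textstyle|B_2\cap\{|\sn-c|>s\}|\le C\eps/s,\qquad|\int(\sn-c)\phi|\le C(\phi)\eps\quad(\phi\in C_c^\infty(B_2)). \]
Taking for $s$ a large multiple of $\eps$ gives an integer $0\le j\le C$ with $|c-j|\le C\eps$. Taking $s=1/2$ gives $|B_2\cap\{\sn\ne j\}|\le C\eps$, so $\int_{B_2}(\sn-j)^-\le C\eps$. The second estimate, with $\phi\ge0$ equal to one on $B_1$, then bounds the positive part.
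\end{proof}

The third says, roughly, that $2m-\tr F$ receives no positive contribution from concentration in codimension two or more. A subscript $s$ denotes convolution with the heat kernel at time $s$.

\begin{lemma}\label{lem:entropy}
Let $\lambda\ne0$ be a compactly supported measure on $\R^k$ of mass at most one. Let $m,F,b$ be real, matrix and vector valued measures with $|m|,|F|,|b|\le\lambda$. Suppose that $\nabla m=\Div F+b$ and that the symmetric part of $F$ is nonnegative. Then for $0<\eta<1$ and $0<s_0<1/3$,
\[ (2m-\tr F)(\R^k)\le2\eta+\frac{C(k,\eta)}{\sqrt{\log(1/s_0)}}+\int_{\{\lambda_{s_0}\le s_0^{-1+\eta/4}\}}(2m_{s_0}-\tr F_{s_0})^+dx . \]
\end{lemma}

\begin{proof}
Put $\alpha=m_s/\lambda_s$, $A=F_s/\lambda_s$, $u=2\alpha-\tr A$ and $p=\nabla\log\lambda_s$. The functions $\alpha,A,u$ are bounded, and Gaussian decay justifies the integrations by parts below. Since $\lambda_s$ and $\lambda_su$ are caloric, for smooth $\Psi$ we have
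\begin{equation}\label{eq:convex}
(\partial_s-\Delta)(\lambda_s\Psi(u))=-\lambda_s\Psi''(u)|\nabla u|^2 .
\end{equation}
The same holds with $\alpha$ or an entry of $A$ in place of $u$. Taking $\Psi$ to be the square gives the first of the estimates
\begin{equation}\label{eq:heat}
\int_0^1\!\!\int\lambda_s|\nabla(\alpha,A)|^2\le C,\qquad\int\lambda_s|p|^2\le\frac k{2s},\qquad Dp\ge-\frac I{2s}.
\end{equation}
The other two follow from the Cauchy--Schwarz inequality in the formula for $\lambda_s$.

Now choose $\Psi\ge0$ smooth and convex, zero on $(-\infty,\eta]$, with $u-2\eta\le\Psi(u)\le u^+$. Put $\kappa=1-\eta/2$ and $L=\frac\eta4\log(1/s_0)$. Choose $\chi$ nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[L,\infty)$, with $|\chi'|\le C/L$ and $|\chi''|\le C/L^2$. We evaluate $\Psi$ at $u$ and $\chi$ at $\log(s^\kappa\lambda_s)$, and set $G(s)=\int\lambda_s\Psi\chi\,dx$. By \eqref{eq:convex},
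\[ G'\le\int\lambda_s\Psi\,(\partial_s+\Delta)\chi=\int\lambda_s\Psi\chi'\Big(\frac\kappa s+\Div p\Big)-\lambda_s\chi'\,\nabla(\Psi(u))\cdot p . \]
Here the term $\Psi\chi'\Delta\lambda_s$ has been integrated by parts.

Where $\Psi\neq0$ we have $\eta/2\le\alpha\le1$ and $\tr A\le2\kappa\alpha$. So \eqref{eq:heat} gives $A\bullet Dp\ge-\kappa\alpha/s$, that is,
\[ \kappa/s+\Div p\ge\alpha^{-1}(\alpha I-A)\bullet Dp . \]
Insert this, using $\chi'\le0$, and integrate by parts with $\Div(m_sI-F_s)=b_s$. The result is
\[ G'\le C(k,\eta)\int\lambda_s\big(L^{-1}|p||\nabla(\alpha,A)|+L^{-2}|p|^2+L^{-1}|p|\big). \]
By \eqref{eq:heat}, $G(1)\le G(s_0)+C(\log(1/s_0))^{-1/2}$. At $s=1$ we have $\chi=1$, so $G(1)\ge(2m-\tr F)(\R^k)-2\eta$. At $s=s_0$, $\chi$ vanishes unless $\lambda_{s_0}\le s_0^{-1+\eta/4}$.
\end{proof}

\section{Brakke Flows near a Smooth Graph}\label{sec:graph}

\subsection{The Height}

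\begin{lemma}\label{lem:height}
Suppose \eqref{eq:density} holds and $r|D^2g|\le1$ on $\bP(a,2r)$. Then, with $C=C(n,k,\Lambda)$,
\begin{multline*}
\sup_{\spt\|V\|\cap\bP(a,r)}|w_g|^2+r^{-k}\int_{\bP(a,r)}|S-P_g|^2dV\\
\le Cr^{-k-2}\int_{\bP(a,2r)}|w_g|^2d\|V\|+Cr^4\sup_{\bP(a,2r)}|\mathcal Dg|^2 .
\end{multline*}
\end{lemma}

\begin{proof}
Scale to $r=1$ and write $w=w_g$. The map $Dw$ has kernel $P_g$, and $Dw\,Dw^{\top}\ge I$. Hence $|S-P_g|^2\le2|Dw\,S|^2$. Since
\begin{equation}\label{eq:Lw}
L_Sw=-\mathcal Dg+(S-P_g)\bullet D^2g ,
\end{equation}
we obtain
\begin{equation}\label{eq:sub}
L_S|w|^2\le-|Dw\,S|^2+(1+2|D^2g|^2)|w|^2+|\mathcal Dg|^2 .
\end{equation}
For the supremum, apply \eqref{eq:mv} to $\exp(-3(t-t_a))(|w|^2+\sup|\mathcal Dg|^2)$. For the integral, test \eqref{eq:brakke} with $\zeta^2|w|^2$, for a cutoff $\zeta$, times a nonincreasing approximation of $\mathbf 1_{\{t<t_a\}}$.
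\end{proof}

We say that Brakke flows $V_i$ \emph{flatten to $Q\,T_0$}, where $Q$ is a positive integer, if the following hold. They are defined near $\bP_{R_i}$ with $R_i\to\infty$. They satisfy \eqref{eq:density} there with one constant $\Lambda$. They converge to $Q\,v(T_0)$ on $\{t<0\}$.

\begin{lemma}\label{lem:mean}
Let $V_i$ flatten to $Q\,T_0$. Let $g_i$ converge smoothly on compact sets to a linear map $T\to T^\perp$ with graph $T_0$. Let $\eps_i>0$. Suppose that $w_{g_i}/\eps_i$ is bounded on $\spt\|V_i\|\cap\bP_R$ for each $R$, and that $\mathcal Dg_i/\eps_i\to\psi$ locally uniformly. Then a subsequence of $\eps_i^{-1}w_{g_i}\|V_i\|$ converges on $\{t<0\}$ to $\bar w\,Q\|v(T_0)\|$, where $(\partial_t-\Delta_{T_0})\bar w=-\psi$.
\end{lemma}

\begin{proof}
The second form of \eqref{eq:brakke} gives $\int|h|^2d\|V_i\|\to0$ locally in $\{t<0\}$. Let $\zeta\ge0$ be a test function supported there. Let $u$ be a large constant plus or minus a component of $w_{g_i}/\eps_i$. Test \eqref{eq:brakke} with $\zeta u$, and use \eqref{eq:fv} with $u\nabla\zeta-\zeta\nabla u$. This gives
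\[ \textstyle0\le\int u\,(\partial_t\zeta+S\bullet D^2\zeta+2h\cdot\nabla\zeta)+\zeta L_Su\,dV_i . \]
By \ref{lem:height}, the last term of \eqref{eq:Lw} is $o(\eps_i)$ in $L^2$. Let $i\to\infty$ with both signs.
\end{proof}

\subsection{Fermi Coordinates}

\begin{definition}\label{def:bu}
A \emph{blow-up sequence of growth $d\ge1$} consists of flows $V_i$ flattening to $Q\,\R^k$, smooth maps $g_i$ with values in $\R^{n-k}$, and positive numbers $\eps_i\to0$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\Theta(V_i,0)\ge Q$, $g_i(0)=0$ and $Dg_i(0)=0$;
\item on compact sets, $g_i\to0$ smoothly and $\mathcal Dg_i/\eps_i\to0$ uniformly;
\item $\limsup_i\eps_i^{-1}\sup_{\spt\|V_i\|\cap\bP_R}|w_{g_i}|\le\Lambda R^d$ for all $R\ge1$.
\end{enumerate}
\end{definition}

Until the end of section \ref{sec:blowup} we fix such a sequence and mostly drop the index $i$. Statements on a bounded subset of $\{t\le0\}$ are made for all large $i$. The letter $\delta$ denotes numbers which, for each bounded set, tend to zero as $i\to\infty$. It may change from line to line.

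Rescaling by a fixed $R\ge1$, and replacing $\eps_i$ by $R^{d-1}\eps_i$, gives a blow-up sequence with the same constants. So an estimate on one backward cylinder about $0$ extends to $\bP_R$, with a constant that grows polynomially in $R$.

\begin{para}
Apply the Gram--Schmidt process to the coordinate tangent and normal vectors of the graph of $g(t,\cdot)$. This gives an orthogonal matrix $O(t,x)$ close to $I$, with $O(0)=I$. Its first $k$ columns span the tangent plane $P$, and its other columns $n_\beta$ are normal. Put
\[ \textstyle\Psi(t,x,y)=(x,g(t,x))+\sum_\beta y_\beta n_\beta(t,x). \]
Let $\xi=(x,y)$ be the inverse of $\Psi(t,\cdot)$, and let $\omega=\det D\xi$. Then $|y|$ is the distance to the graph, and it is comparable to $|w_g|$. We call $x$ horizontal and $y$ vertical. Define
\begin{gather*}
\hm_t=\xi_\sharp(\omega\mu(t)),\qquad \hm=\hm_t\,dt,\qquad \sS=O^\top SO,\qquad \sh=O^\top(h-S^\perp\nabla\log\omega),\\
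e=S\bullet P^\perp=\tfrac12|S-P|^2,\qquad q=\sqrt e+|y|+\eps,\qquad \varrho=\|(t,\xi)\| .
\end{gather*}
The matrix $\sS$ is an orthogonal projection and $\sS\sh=0$. It differs from the projection onto $\R^k$ by $O(e)$ in the diagonal blocks and by $O(\sqrt e)$ in the others. The horizontal part of $\sh$ has length at most $\sqrt e|\sh|$. We work in $\{|y|<1\}$. There the support has $|y|\le C\eps$, so test functions need no cutoff in $y$.
\end{para}

The next lemma says that $(\hm,\sS,\sh)$ satisfies \eqref{eq:fv} and \eqref{eq:brakke} up to small errors. For stationary varifolds, a closely related form of the horizontal part of \eqref{eq:V} appears in \cite[Section 2]{OA1}.

\begin{lemma}\label{lem:fermi}
There are a matrix $\sT$, vectors $\mathsf b,\mathsf u$ and a scalar $\mathsf c$, defined $\hm$ almost everywhere, with the following properties. Let $\varphi(t,\xi)$ be smooth with compact support in $x$. For almost every $t$ and $1\le\alpha\le n$,
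\begin{equation}\label{eq:V}
\textstyle\int\sum_\gamma\sT_{\gamma\alpha}\partial_\gamma\varphi+\mathsf b_\alpha\varphi\,d\hm_t=0 .
\end{equation}
If $\varphi\ge0$ then, as distributions in $t$,
\begin{equation}\label{eq:B}
\textstyle\frac d{dt}\int\varphi\,d\hm_t\le\int\partial_t\varphi+\mathsf u\cdot\nabla\varphi+(\mathsf c-|\sh|^2)\varphi\,d\hm_t .
\end{equation}
With $\varpi=\delta(\varrho\sqrt e+|y|)\le\delta q$, we have:
\begin{enumerate}[label=(\alph*)]
\item the diagonal blocks of $\sT-\sS$ are bounded by $q\varpi$, and the others by $\varpi$;
\item the horizontal parts of $\mathsf b-\sh$ and $\mathsf u-\sh$ are bounded by $\varpi|\sh|+\delta q^2$, and their vertical parts by $\varpi|\sh|+\delta q$;
\item $|\mathsf c|\le\delta q(q+|\sh|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $\nabla$ and $D$ refer to $z$, while $\partial_\alpha$, for $\alpha\in\{t,1,\dots,n\}$, refers to the coordinates $(t,\xi)$. Regard $Y_\alpha=\partial_\alpha\Psi$ as a vector field in $z$. Then $\partial_\alpha\log\omega=-\Div Y_\alpha$, so
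\[ c_\alpha:=S\bullet DY_\alpha+\partial_\alpha\log\omega=-S^\perp\bullet DY_\alpha . \]
Put $\tilde h=O\sh$ and $Z=S^\perp(Y_t-\nabla\log\omega)$. Equation \eqref{eq:fv} for the field $\omega\varphi Y_\alpha$, with $1\le\alpha\le n$, reads
\[ \textstyle\int\big[S\nabla\varphi\cdot Y_\alpha+\varphi\,(\tilde h\cdot Y_\alpha+c_\alpha)\big]\omega\,d\mu(t)=0 . \]
Add \eqref{eq:fv} for $\omega\varphi Y_t$ to the first form of \eqref{eq:brakke} for $\omega\varphi$. Using $Sh=0$ we get
\[ \textstyle\frac d{dt}\int\varphi\omega\,d\mu(t)\le\int\big[\partial_t\varphi+(\nabla\varphi-\varphi\tilde h)\cdot(\tilde h-Z)+\varphi c_t\big]\omega\,d\mu(t). \]
Write the matrix $(Y_1,\dots,Y_n)$ as $OM$. These two formulas are \eqref{eq:V} and \eqref{eq:B}, with
\[ \sT=M^{-1}\sS M,\quad\mathsf b=M^\top\sh+(c_\alpha)_{\alpha=1}^n,\quad\mathsf u=M^{-1}(\sh-O^\top Z),\quad\mathsf c=\tilde h\cdot Z+c_t . \]
The stated bounds follow by block multiplication from three observations.

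First, the vertical columns of $M-I$ vanish. Its upper left block is bounded by $\delta\varrho$, because $Dg(0)=0$. Its lower left block is bounded by $\delta|y|$.

Second, the symmetric part of $DY_\alpha$, evaluated on $(Y_\beta,Y_\gamma)$, equals $\frac12\partial_\alpha(Y_\beta\cdot Y_\gamma)$. Let $\alpha$ be $t$ or horizontal. Then this form is bounded by $\delta$, vanishes on $P^\perp\times P^\perp$, and is bounded by $\delta|y|$ on $P\times P^\perp$. Hence $|c_\alpha|\le\delta q^2$. If $\alpha$ is vertical then $DY_\alpha$ vanishes on $P^\perp$, so $|c_\alpha|\le\delta q$.

Third, on the graph $P^\perp\nabla\log\omega$ is the mean curvature and $P^\perp Y_t$ is the normal velocity. So \ref{def:bu}(b) gives $|Z|\le\delta q$. As $SZ=0$, also $|PZ|\le\delta q^2$.
\end{proof}

\subsection{Mass and Energy}

\begin{para}\label{p:count}
The mass excess and the tilt excess are the measures on $\R^k$
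\[ m_t=x_\sharp\hm_t-Q\mathscr L^k,\qquad\nu_t=x_\sharp(e\hm_t). \]
Let $A\ge0$ be the horizontal block of $\sS^\perp$, so that $\tr A=e$. Put $\mathsf J=\det(I-A)^{1/2}$. The Jacobian of $x$ along $S$ is $\omega\mathsf J$. By integrality and the area formula, $x_\sharp(\mathsf J\hm_t)=\sn_t\mathscr L^k$, where $\sn_t\ge0$ is integer valued. From $1-e\le\mathsf J^2\le1$ we get
\begin{equation}\label{eq:jac}
0\le1-\mathsf J\le e,\qquad2(1-\mathsf J)\le e+e^2 .
\end{equation}
For $\varphi=\varphi(x)$ and horizontal $\alpha$, \eqref{eq:V} says that
\begin{equation}\label{eq:hor}
\begin{gathered}
\nabla m_t=\Div F+b,\\
|F-x_\sharp(A\hm_t)|\le\delta\,x_\sharp(q^2\hm_t),\qquad|b|\le C\,x_\sharp((q^2+q|\sh|)\hm_t).
\end{gathered}
\end{equation}
By \eqref{eq:jac}, also $\nabla\sn_t=\Div F'+b$ with $|F'|\le Cx_\sharp(q^2\hm_t)$. Finally, the last sentence of \ref{p:brakke} and the convergence of $V_i$ give
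\begin{equation}\label{eq:upper}
\limsup_{i\to\infty}\sup_{-1<t<0}m_t(\phi)\le0\qquad\text{for }0\le\phi\in C_c^\infty(\R^k).
\end{equation}
\end{para}

The weights in the next lemma allow for a loss of mass just before time zero.

\begin{lemma}\label{lem:energy}
There are $\tau_0\in(0,1)$ and $C$, depending only on $n,k,Q,\Lambda,d$, such that for almost every $t\in(-\tau_0,0)$,
\begin{equation}\label{eq:mass}
\textstyle|m_t|(B_1)\le C\tau^{-k/2}\int_{|x|<4}q^2+q|\sh|\,d\hm_t ,
\end{equation}
and, for every $R\ge1$ and large $i$,
\begin{equation}\label{eq:energy}
\int_{-R^2}^0\Big(\tau^{2k+2}|m_t|(B_R)+\int_{|x|<R}q^2+\tau^{2k+2}|\sh|^2\,d\hm_t\Big)dt\le CR^C\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the integral in \eqref{eq:mass}. By \ref{lem:const} and \ref{p:count}, there is an integer $j\ge0$ with $|x_\sharp\hm_t-j\mathscr L^k|(B_1)\le C\mathcal E$. If $j=Q$, this is \eqref{eq:mass}. If $j>Q$, then $\mathcal E\ge c$ by \eqref{eq:upper}.

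Suppose $j<Q$. For small $\tau_0$, \ref{p:mono} and \ref{def:bu}(a) give $\int_{|z|<1/2}\Phi_0\,d\mu(t)\ge Q-\frac14$. Since $|x|\le(1+\delta)|z|+\delta\tau$, the function $\Phi_0/\omega$ is at most a Gaussian in $x$ with integral $1+\delta$ and supremum $C\tau^{-k/2}$. Thus $Q-\frac14\le(1+\delta)j+C\tau^{-k/2}\mathcal E$, and $\mathcal E\ge c\tau^{k/2}$. In both of the last cases \eqref{eq:mass} follows from $|m_t|(B_1)\le C$.

The bound for $q^2$ in \eqref{eq:energy} follows from \ref{lem:height}. Let $\zeta(x)$ be a smooth radially nonincreasing cutoff, equal to one on $B_4$ and supported in $B_5$. Write $\zeta^2=\phi+\Div X$, where $\phi$ is radial and supported in $B_1$, and $X$ is radial and supported in $B_5$. Integrating inwards from $|x|=5$ shows that $|X|\le C\zeta$. So \eqref{eq:mass} and \eqref{eq:hor} give
\[ \textstyle|m_t(\zeta^2)|\le C\tau^{-k/2}\int_{|x|<5}q^2+\zeta q|\sh|\,d\hm_t . \]
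Let $\vartheta(t)\ge0$ vanish near $-\tau_0$ and equal $\tau^{k+1}$ on $(-\tau_0/2,0)$. Then $|\vartheta'|\le C\tau^{k/2}$. Integrating \eqref{eq:B} for $\varphi=\vartheta^2\zeta^2$ over $(-\tau_0,0)$ gives
\[ \textstyle\int\vartheta^2\zeta^2|\sh|^2d\hm\le\int2\vartheta\vartheta'm_t(\zeta^2)\,dt+C\int_{|x|<5}q^2+\vartheta\zeta q|\sh|\,d\hm . \]
The first term on the right is bounded by a multiple of the second. Young's inequality gives $\int\vartheta^2\zeta^2|\sh|^2d\hm\le C\eps^2$. Combine this with \eqref{eq:mass} and rescale.
\end{proof}

\section{The Signed Excess of a Time Slice}\label{sec:signed}

\begin{proposition}\label{prop:signed}
Let $0<\tau_1<\tau_0$, $0\le\phi\in C_c^\infty(B_{1/4})$ and $\eta_0>0$. For large $i$ and almost every $t\in(-\tau_0,-\tau_1)$,
\[ \textstyle(2m_t-\nu_t)(\phi)\le\eta_0\,\sigma^2,\qquad\text{where }\sigma^2=\eps^2+\int_{|x|<4}q^2+|\sh|^2\,d\hm_t . \]
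\end{proposition}

\begin{proof}
Suppose this fails along a subsequence, at times $t_i$ at which \eqref{eq:V}, \ref{p:count} and \eqref{eq:mass} hold. We drop $t_i$ from the notation, so that in this proof $\hm$ is the time slice. By \eqref{eq:upper}, $\sigma\to0$. Since $|y|\le C\sigma$ on the support, \eqref{eq:density} gives
\begin{equation}\label{eq:cyl}
x_\sharp\hm(B_{2\sigma}(x))\le C\sigma^k\qquad(x\in B_2).
\end{equation}
Let $\lambda$ be the restriction to $B_1$ of $|m|+x_\sharp((q^2+|\sh|^2)\hm)$. By \eqref{eq:mass} its mass is at most $C\sigma^2$. Fix $\eta\in(0,1)$ and define
\[ \mathcal G=\{x\in B_{1/4}:\lambda(B_{30\sigma}(x))\le\sigma^{k+\eta/4}\}. \]
Let $\mathcal G'$ be the $4\sigma$-neighbourhood of $\mathcal G$. Steps 1--3 treat $\mathcal G$, and Step 4 treats its complement.

\emph{Step 1: a two-point estimate.} Primes denote values at a second point $\xi'$. For $0<s<1$ let $\mathcal S(\xi)=\{\xi':|x-x'|\le\sigma,\ |y-y'|\le s\sigma\}$. We claim that, with $C$ independent of $s$,
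\begin{equation}\label{eq:two}
\int_{|x|<1/3}\sigma^{-k}\int_{\mathcal S(\xi)}\big(\sqrt e-\sqrt{e'}\big)^2\,d\hm'\,d\hm\le(Cs+o(1))\,\sigma^2 .
\end{equation}

Fix a vertical index $\beta$. Let $G(x)=\sigma^{-k}G_0(x/\sigma)$, where $G_0\ge0$ is smooth, even, equal to one on $B_1$ and supported in $B_2$. Let $\psi$ be smooth and odd, with $|\psi|\le2$. We require that its derivative satisfies $0\le\dot\psi\le(s\sigma)^{-1}$, with equality on the right on $[-s\sigma,s\sigma]$. Evaluate $G$ at $x-x'$ and $\psi$ at $y_\beta-y_\beta'$, and put
\[ \textstyle\varphi(\xi)=\int G\psi\,d\hm' . \]
By \eqref{eq:cyl}, $|\varphi|\le C$. Clearly $\partial_\beta\varphi=\int G\dot\psi\,d\hm'$. For horizontal $j$, \eqref{eq:V} in the variable $\xi'$ gives
\[ \partial_j\varphi=-\int\sT'_{\beta j}G\dot\psi\,d\hm'+\mathcal R_j,\qquad|\mathcal R_j|\le\frac C{\sigma^{k+1}}\int_{|x'-x|<2\sigma}q'+\sigma|\sh'|\,d\hm' . \]
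By \eqref{eq:cyl} and the Cauchy--Schwarz inequality, $\int_{|x|<1}q|\mathcal R_j|\,d\hm\le C\sigma$.

Let $\zeta(x)\ge0$ equal one on $B_{1/2}$ and have support in $B_{3/4}$. Apply \eqref{eq:V} to $\zeta\varphi$ with $\alpha=\beta$. The terms in which $\varphi$ is not differentiated are bounded by $C\int q+|\sh|\,d\hm\le C\sigma$. Therefore
\[ \iint\zeta(x)\,G\dot\psi\,\Big(\sT_{\beta\beta}-\sum_{j\le k}\sT_{j\beta}\sT'_{\beta j}\Big)d\hm'\,d\hm\le C\sigma . \]
Replace $\sT$ by $\sS$, and $\zeta(x)$ by $\frac12(\zeta(x)+\zeta(x'))$. This changes the left side by at most $C(\delta+\sigma)\sigma/s$. Now symmetrise in $\xi,\xi'$. As $\sS$ is a projection, $\sum_j\sS_{j\beta}^2\le\sS_{\beta\beta}$, and so
\[ \textstyle\sS_{\beta\beta}+\sS'_{\beta\beta}-2\sum_{j\le k}\sS_{j\beta}\sS'_{j\beta}\ge\big(\sqrt{\sS_{\beta\beta}}-\sqrt{\smash[b]{\sS'_{\beta\beta}}}\big)^2 . \]
Multiply by $s\sigma$ and sum over $\beta$. Since $e=\sum_\beta\sS_{\beta\beta}$, the triangle inequality gives \eqref{eq:two}.

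\emph{Step 2: $\int_{x\in\mathcal G'}e^2\,d\hm=o(\sigma^2)$.} Let $W$ be the set of points $z$ over $B_{1/3}$ with $\boldsymbol\Theta^k(\mu,z)\ge1$ and
\[ \textstyle\int_{\mathbf B(z,r)}|h|\,d\mu\le\sigma^{-1/2}\mu(\mathbf B(z,r))\quad\text{for all }r\le4\sigma . \]
We have $|h|\le|\sh|+\delta$. So a ball violating this inequality has measure at most $4\sigma$ times the integral of $|\sh|^2$ over it. By Besicovitch's theorem, the points over $B_{1/3}$ not in $W$ have measure at most $C\sigma^3$.

Take any points $z_i\in W$ over $\mathcal G'$, and rescale the slices about $z_i$ by $1/\sigma$. In $\mathbf B(0,2)$ their first variations tend to zero. Their tangent planes tend to $\R^k$ in measure, by the definition of $\mathcal G$. So a limit varifold is stationary with horizontal tangent planes, and its weight is invariant under horizontal translations. By the monotonicity formula \cite[5.1]{All}, it has density at least one at the origin. It therefore contains the horizontal disc through the origin, with multiplicity at least one.

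Consequently there is $c>0$, independent of $s$, such that $\hm(\mathcal S(\xi))\ge c\sigma^k$ at all points of $W$ over $\mathcal G'$, once $i$ is large. Fix $\theta>0$. The part of $\mathcal S(\xi)$ on which $e'>\theta/4$ has measure $o(\sigma^k)$. Hence \eqref{eq:two} gives
\[ \hm\{x\in\mathcal G',\ e>\theta\}\le(Cs/\theta+o(1))\,\sigma^2 . \]
As $s$ is arbitrary, this measure is $o(\sigma^2)$. The integral of $e^2$ over $\{e\le\theta\}$ is at most $\theta\sigma^2$. As $e\le k$ and $\theta$ is arbitrary, Step 2 follows.

\emph{Step 3: $(2m-\nu)^+(\mathcal G)=o(\sigma^2)$.} By \eqref{eq:jac},
\[ 2m-\nu\le2(\sn-Q)\mathscr L^k+x_\sharp(e^2\hm). \]
So it suffices to bound $\int_{\mathcal G}|\sn-Q|$. Let $x\in\mathcal G$ be a Lebesgue point with $\sn(x)\neq Q$. The mean of $|\sn-Q|$ over $B_r(x)$ is $o(1)$ for $\sigma\le r\le20\sigma$, and its limit as $r\to0$ is at least $1$. Let $r<\sigma$ be the largest radius at which this mean is $1/2$. The mean of $|\sn-j|$ over $B_r(x)$ is then at least $1/2$ for every integer $j$. Moreover $\int_{B_{20r}(x)}(\sn+Q)\le Cr^k$. Lemma \ref{lem:const}, rescaled, gives
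\[ cr^k\le\int_{x^{-1}B_{4r}(x)}q^2+rq|\sh|\,d\hm\le C\int_{x^{-1}B_{4r}(x)}e+\sigma^2+\sigma^2|\sh|^2\,d\hm . \]
For any $\theta>0$ and large $i$ we have $e+\sigma^2\le\theta\mathsf J+C(\theta)e^2$. The integral of $\mathsf J$ is $\int_{B_{4r}(x)}\sn\le Cr^k$. Choosing $\theta$ small, we get
\[ r^k\le C\int_{x^{-1}B_{4r}(x)}e^2+\sigma^2|\sh|^2\,d\hm . \]
Vitali's covering lemma for the balls $B_{4r}(x)$, together with Step 2, now gives $\int_{\mathcal G}|\sn-Q|\le o(\sigma^2)+C\sigma^4$.

\emph{Step 4.} By \eqref{eq:hor}, the measures $\tilde m=\phi m+\delta\lambda$ and $\tilde F=\phi F+\delta\lambda I$ satisfy $\nabla\tilde m=\Div\tilde F+\tilde b$ with $|\tilde b|\le C\lambda$. For a suitable $\delta$, the symmetric part of $\tilde F$ is nonnegative. Divide by $C\sigma^2$ and apply \ref{lem:entropy} with $s_0=\sigma^2$. With $C$ independent of $\eta$, this gives
\[ (2m-\nu)(\phi)\le(C\eta+o(1))\sigma^2+\int_{\mathcal X}\big(\phi\,(2m-\nu)^+\big)_{s_0}dx,\qquad\mathcal X=\{\lambda_{s_0}\le C\sigma^{\eta/2}\}. \]
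If $\dist(x,\mathcal X)\le L\sigma$, then $\lambda(B_{30\sigma}(x))\le C(L)\sigma^{k+\eta/2}$. Hence $\dist(x,\mathcal X)/\sigma\to\infty$ uniformly on $B_{1/4}\setminus\mathcal G$. So the last integral is at most $C(2m-\nu)^+(\mathcal G)+o(\sigma^2)$, which is $o(\sigma^2)$ by Step 3. Taking $C\eta<\eta_0$ gives a contradiction.
\end{proof}

\section{Blow-ups and their Frequency}\label{sec:blowup}

\subsection{Huisken's Formula relative to the Graph}

Put $\Phi=\Phi_0(t,\xi)$, $\bar\Phi=\Phi_0(t,(x,0))$ and $\sfs=\sh+\sS^\perp\xi/2\tau$. For $R\ge1$ let $\zeta(x)=\zeta_1(x/R)$, where $\zeta_1$ is a fixed cutoff equal to one on $B_1$ and supported in $B_2$. Define
\[ \textstyle W_i(t)=\int\zeta\Phi\,d\hm_t-Q\int\zeta\bar\Phi\,dx . \]

\begin{lemma}\label{lem:huisken}
On the support, $|y|\le C\eps\varrho^{3/4}$ where $\varrho\le1$ and $t\le0$. For each $\tau_1>0$ there are numbers $\kappa(R)$, tending to zero as $R\to\infty$, such that for large $i$ and almost every $t\in(-\tau_1,0)$,
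\begin{equation}\label{eq:H}
(1-\delta)\int_t^0\!\!\int\zeta\Phi|\sfs|^2\,d\hm\le W_i(t)+(\delta+\kappa(R))\,\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sK$ be $\eps$ plus the supremum of $|y|\varrho^{-3/4}$ over the part of the support where $0<\varrho\le1$ and $t\le0$. It is finite because $|y|\le\varrho$. Put
\[ \tilde q=q+|y|/\varrho,\qquad\mathsf r=\Phi\varrho^3\tau^{-2}\tilde q^2 . \]
By \ref{lem:height}, the integral of $\tilde q^2$ over $\{r/2\le\varrho\le r\}$ is at most $C\sK^2r^{k+3/2}$. Also $\mathsf r\le(\varrho^2/\tau)\mathsf r\le C\varrho^{-k-1}\tilde q^2$. Summing over dyadic $r$, we find that on bounded sets
\begin{equation}\label{eq:err}
\textstyle\int(\varrho^2/\tau)\,\mathsf r\,d\hm\le C\sK^2 .
\end{equation}

Let $\psi(\xi)\ge0$. Take \eqref{eq:B} for $\psi\Phi$, and add \eqref{eq:V} for $\psi\,\partial_\alpha\Phi$, summed over $\alpha$. The coefficient of $\psi$ in the resulting integrand is
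\[ \partial_t\Phi+\sT\bullet D^2\Phi+(\mathsf u+\mathsf b)\cdot\nabla\Phi+(\mathsf c-|\sh|^2)\Phi . \]
With $\sS,2\sh,0$ in place of $\sT,\mathsf u+\mathsf b,\mathsf c$, this equals $-\Phi|\sfs|^2$, by Huisken's identity. To bound the difference we use \ref{lem:fermi} together with
\begin{gather*}
\varpi\le\delta\varrho\tilde q,\qquad|\sh|\le|\sfs|+\varrho\tilde q/\tau,\qquad\nabla\Phi=-\Phi\xi/2\tau,\\
|D^2\Phi|\le C\Phi\varrho^2/\tau^2,\qquad|D_xD_y\Phi|\le\Phi\varrho|y|/\tau^2 .
\end{gather*}
The difference is at most $\delta\mathsf r+\delta\Phi(\varrho^2/\tau)\tilde q|\sh|\le\delta\mathsf r+\delta\Phi|\sfs|^2$. Thus
\begin{equation}\label{eq:W}
\frac d{dt}\int\psi\Phi\,d\hm_t\le\int\psi\big(\delta\mathsf r-(1-\delta)\Phi|\sfs|^2\big)+\Phi\nabla\psi\cdot\Big(\mathsf u-\frac{\sT\xi}{2\tau}\Big)d\hm_t .
\end{equation}

First take $\psi=\zeta$. The last term of the integrand vanishes unless $R\le|x|\le2R$. There it equals
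\[ \nabla\zeta\cdot\nabla\bar\Phi+O\big(\exp(-R^2/5\tau)(q^2+q|\sh|)\big). \]
We have $\int\nabla\zeta\cdot\nabla\bar\Phi\,dx=\frac d{dt}\int\zeta\bar\Phi\,dx$. So in $W_i'$ the function $\nabla\zeta\cdot\nabla\bar\Phi$ is integrated only against $m_t$. By \eqref{eq:energy}, the cutoff terms contribute at most $\kappa(R)\eps^2$ over $(-\tau_1,0)$. Since $\xi=z+O(\|(t,z)\|^2)$ and $\omega(0)=1$, we have $W_i(t)\to\Theta(V_i,0)-Q\ge0$ as $t\uparrow0$. With \eqref{eq:err}, this proves \eqref{eq:H} with $\delta\sK^2$ in place of $\delta\eps^2$.

It remains to show that $\sK\le C\eps$. Take $R=1$. Average the inequality just proved over $t\in(-3,-2)$ and use \eqref{eq:energy}. This gives
\begin{equation}\label{eq:s}
\textstyle\int_{-2}^0\int\zeta\Phi|\sfs|^2d\hm\le C\eps^2+\delta\sK^2 .
\end{equation}
Now take $\psi=\zeta|y|^2$ in \eqref{eq:W}, and let $I(t)=\int\zeta|y|^2\Phi\,d\hm_t$. The vertical part of $\mathsf u-\sT\xi/2\tau$ is $-y/2\tau+O(|\sfs|+\delta\tilde q\varrho^2/\tau)$. By Young's inequality,
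\begin{multline*}
I'\le-\frac{3I}{4\tau}+C\tau\int\zeta\Big(\Phi|\sfs|^2+\delta\frac{\varrho^2}\tau\mathsf r\Big)d\hm_t\\
+C\eps^2\exp(-1/5\tau)\int_{|x|<2}1+|\sh|\,d\hm_t .
\end{multline*}
Multiply by $\tau^{-3/4}$ and integrate from a time in $(-2,-1)$, where $I\le C\eps^2$. By \eqref{eq:energy}, \eqref{eq:err} and \eqref{eq:s}, we obtain $I(t)\le(C\eps^2+\delta\sK^2)\tau^{3/4}$ for almost every $t\in(-1,0)$.

Let $r\le1/4$ and $0<\theta<1$. On $\bP_{2r}$ use this bound where $\tau\ge\theta r^2$, and the definition of $\sK$ where $\tau<\theta r^2$. This gives
\[ \textstyle r^{-k-2}\int_{\bP_{2r}}|y|^2d\|V\|\le\big(C\theta\sK^2+C(\theta)(\eps^2+\delta\sK^2)\big)r^{3/2}. \]
Use \ref{lem:height} at these radii and \ref{def:bu}(c) at larger ones. We obtain $\sK^2\le C\theta\sK^2+C(\theta)(\eps^2+\delta\sK^2)$. Choose $\theta$ small and then $i$ large.
\end{proof}

\subsection{The Limit}

Along a subsequence, $\eps_i^{-2}|y|^2\|V_i\|$ converges on $\{t<0\}$ to a measure $f^2\,dx\,dt$ on $(-\infty,0)\times\R^k$, where $0\le f\le C(1+\|(t,x)\|)^d$. We call $f$ a \emph{blow-up of growth $d$}. Put
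\[ F(s)(x)=\tau^{-1/2}f(-\tau,\tau^{1/2}x),\qquad s=\log\tau . \]
Norms and inner products of $F$ are taken in $L^2(\bar\Phi(-1,\cdot)\,dx)$, and $\dot F=\partial_sF$.

\begin{proposition}\label{prop:limit}
A blow-up $f$ lies in $W^{1,2}_{\rm loc}$ and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $f\le C\|(t,x)\|^{3/4}$ near the origin.
\item For almost every $s$,
\[ \textstyle\int_{-\infty}^s\|\dot F\|^2\le\frac12\langle F,\dot F\rangle(s),\qquad\|\nabla F\|^2\le\frac12\|F\|^2+\langle F,\dot F\rangle . \]
\item $f$ is not of the form $c\tau^p$ with $c>0$ and $p\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from \ref{lem:huisken}. By \eqref{eq:energy} we may assume that $\eps^{-2}m_t\,dt\to\bar m$ and $\eps^{-2}\nu_t\,dt\to\bar\nu$ on $\{t<0\}$. Both limits have polynomial growth in $x$. By \ref{prop:signed}, \eqref{eq:energy} and rescaling,
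\begin{equation}\label{eq:sign}
2\bar m\le\bar\nu .
\end{equation}

Let $\phi(t,x)\ge0$ be a test function supported in $\{t<0\}$. Apply \eqref{eq:B} to $\phi\,(C\pm|y|^2/\eps^2)$, with $C$ large. Apply \eqref{eq:V} to $\phi|y|^2/\eps^2$, with $\alpha=j$ horizontal. The error terms tend to zero, by \ref{lem:fermi} and \eqref{eq:energy}. We obtain the weak limits
\begin{equation}\label{eq:weak}
\eps^{-2}(y\cdot\sh)\,\hm\to\tfrac12\partial_tf^2,\qquad\eps^{-2}(y\cdot\sS\mathbf e_j)\,\hm\to\tfrac12\partial_jf^2 .
\end{equation}
Next apply \eqref{eq:V} to $\phi y_\beta/\eps^2$ with $\alpha=\beta$, and sum over vertical $\beta$. With \eqref{eq:weak} this gives
\begin{equation}\label{eq:nu}
\bar\nu=\tfrac12(\Delta-\partial_t)f^2 .
\end{equation}

We will use the following consequence of the Cauchy--Schwarz inequality. Suppose $X_i/\eps_i$ is locally bounded in $L^2(\hm)$. Then a weak limit of $\eps^{-2}(y\cdot X)\hm$ has the form $f\chi\,dx\,dt$, where $\chi=0$ on $\{f=0\}$ and
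\begin{equation}\label{eq:lsc}
\textstyle\int\phi\chi^2\le\liminf\eps^{-2}\int\phi|X|^2d\hm .
\end{equation}
By \eqref{eq:weak}, the functions $(f^2+\theta)^{1/2}$ are therefore bounded in $W^{1,2}_{\rm loc}$ as $\theta\downarrow0$. So $f\in W^{1,2}_{\rm loc}$. Taking for $X$ the vertical parts of the vectors $\sS\mathbf e_j$ gives $|\nabla f|^2\le\bar\nu$. For $X=\sh$ we have $\chi=\partial_tf$. For $X=\sfs$, since $y\cdot\sS y\le e|y|^2$, we have
\[ \chi=\partial_tf+(f-x\cdot\nabla f)/2\tau . \]
In the self-similar variables this is $-\tau^{-1/2}\dot F$.

Divide \eqref{eq:H} by $\eps^2$. Let $i\to\infty$ and then $R\to\infty$. As distributions in $t$,
\[ \textstyle\int_{-\infty}^s\|\dot F\|^2\le\int\bar\Phi\,(\bar m-f^2/4\tau), \]
where the last integral is over $x$ only. By \eqref{eq:nu}, $\int\bar\Phi\,\bar\nu=\frac12\|F\|^2+\langle F,\dot F\rangle$. This proves the second inequality of (b). It also gives
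\begin{equation}\label{eq:HS}
\textstyle\int_{-\infty}^s\|\dot F\|^2+\int\bar\Phi\,(\frac12\bar\nu-\bar m)\le\frac12\langle F,\dot F\rangle .
\end{equation}
The first inequality of (b) follows by \eqref{eq:sign}.

Suppose $f=c\tau^p$ with $c>0$. Then $F=c\exp((p-\frac12)s)$. So (b) forces $p\ge\frac12$, and its first inequality is an equality. By \eqref{eq:HS}, \eqref{eq:sign} and \eqref{eq:nu},
\[ \bar m=\tfrac12\bar\nu=\tfrac p2c^2\tau^{2p-1}. \]
Apply \eqref{eq:B} to $\zeta^2$, using $|\mathsf u\cdot\nabla\zeta^2|\le\theta\zeta^2|\sh|^2+C(\theta)R^{-2}q^2$ and \eqref{eq:lsc}. Divide by $\eps^2R^k$, and let $i\to\infty$, $R\to\infty$ and $\theta\to0$ in this order. We get $\partial_t\bar m\le-|\partial_tf|^2$. This says $-p^2+p/2\le-p^2$, which is false.
\end{proof}

Let $\mathcal C_d$ be the set of Radon measures on $(-\infty,0)\times\R^n$ that are homogeneous about $0$ with an exponent in $[k+4,k+2+2d]$. It is closed. Place a blow-up $f$ on any plane $T_0$ by a rotation. Let $\lambda_{f,r}$ be the measure $f^2dx\,dt$, rescaled by $1/r$ and normalised so that $\bP_1$ has measure one.

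\begin{lemma}\label{lem:freq}
For $\eta>0$ there is $n_0=n_0(\eta,d,n,k)$ with the following property. If $f\neq0$ is a blow-up of growth $d$, then $\lambda_{f,r}$ is defined for all $r>0$, and $\mathbf d(\lambda_{f,r},\mathcal C_d)<\eta$ for all but $n_0$ dyadic values of $r$.
\end{lemma}

\begin{proof}
By \ref{prop:limit}(b), $\|F\|$ is nondecreasing. Where it is positive, put
\[ \textstyle\Upsilon=2\|F\|^{-2}\int_{-\infty}^s\|\dot F\|^2,\qquad\upsilon=(\log\|F\|)' . \]
Then $0\le\Upsilon\le\upsilon$ and $\Upsilon'=2\|\dot F\|^2/\|F\|^2-2\Upsilon\upsilon$. Hence
\begin{equation}\label{eq:freq}
\|\dot F-\Upsilon F\|^2\le\tfrac12\Upsilon'\,\|F\|^2 .
\end{equation}
So $\Upsilon$ is nondecreasing, and the growth of $f$ gives $\Upsilon\le(d-1)/2$. By \eqref{eq:freq}, $\|F(s+1)\|\le C(d)\|F(s)\|$. In particular $F$ never vanishes.

The Gaussian inequality $\||x|F\|^2\le4k\|F\|^2+16\|\nabla F\|^2$ and \ref{prop:limit}(b) now give $\int_s^{s+1}\||x|F\|^2\le C\|F(s)\|^2$. So half of $\int_s^{s+1}\|F\|^2$ comes from a ball $\{|x|\le C\}$. With the doubling of $\|F\|$, this yields
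\begin{equation}\label{eq:norm}
\textstyle r^{-k-4}\int_{\bP_r}f^2\ge c(k,d)\,\|F(2\log r)\|^2 .
\end{equation}

Let $s=2\log r$, and suppose $\Upsilon(s+L)-\Upsilon(s-L)\le\theta\le1$. Then \eqref{eq:freq} gives
\[ \|F(s+s')-\exp(\Upsilon(s)s')F(s)\|\le C(L,d)\sqrt\theta\,\|F(s)\|\qquad(|s'|\le L). \]
The comparison function corresponds to a function homogeneous of degree $1+2\Upsilon(s)\in[1,d]$. By \eqref{eq:norm}, $\mathbf d(\lambda_{f,r},\mathcal C_d)<\eta$ if $L$ is large and then $\theta$ is small. Since $\Upsilon$ is monotone and bounded, the supposition fails for a bounded number of dyadic $r$.
\end{proof}

\section{Tangent Flows and Smooth Rectifiability}\label{sec:main}

We return to a fixed Brakke flow, and write $\M=\spt\|V\|$. This set is a countable union of relatively compact sets $A$ of the following kind. There are an integer $Q\ge1$ and $r_A>0$ such that
\begin{equation}\label{eq:A}
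Q\le\Theta(V,a)\le\Theta(a,r_A)\le Q+1-r_A\qquad\text{for }a\in A .
\end{equation}
We fix one such $A$. Constants may depend on it, and all parameters $\eta$ are smaller than $r_A$. When using $\mathbf d$, we restrict measures to a compact neighbourhood of $A$. We also fix a finite set $\mathcal T\subset\mathbf G(n,k)$ that is $1/10$-dense in the operator norm.

\subsection{Conical Scales}

\begin{definition}
Fix $N\ge1$. For $T\in\mathcal T$ and $a\in A$ let
\[ \textstyle E_T(a,r)=\min_{p\in\mathcal P_N(T)}\int_{\bP(a,r)}|w_p|^2\,d\|V\| . \]
This is nondecreasing in $r$. If it is positive, let $\Gamma$ be the graph of a minimiser. Let $\lambda_{T,a,r}$ be the measure $\dist(z,\Gamma_t)^2\|V\|$, rescaled about $a$ by $1/r$ and normalised so that $\bP_1$ has measure one. We say that, at $a$, the scale $r$ is:
\begin{enumerate}[label=(\alph*)]
\item \emph{$\eta$-flat}, with plane $T_0$, if $r\le\eta^2$ and $\mathbf d(\|V^{a;r}\|,Q\|v(T_0)\|)\le\eta$;
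\item \emph{$(\eta,T)$-controlled}, if moreover $\|T-T_0\|\le1/2$, $E_T(a,r)>0$, and
\[ E_T(a,Rr)\le R^{k+3+2N}E_T(a,r)\quad\text{for dyadic }1\le R\le1/\eta ; \]
\item \emph{$(\eta,T)$-conical}, if moreover $\mathbf d(\lambda_{T,a,r},\mathcal C_{N+1})\le\eta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:compact}
Let $r_i$ be $(\eta_i,T)$-controlled at $a_i\in A$, with $\eta_i\to0$. Let $V_i=V^{a_i;r_i}$, let $p_i$ be the rescaled minimiser, and let $\eps_i^2=\int_{\bP_1}|w_{p_i}|^2d\|V_i\|$. Along a subsequence:
\begin{enumerate}[label=(\alph*)]
\item $w_{p_i}/\eps_i$ is bounded on each $\spt\|V_i\|\cap\bP_R$, and $\eps_i^{-1}w_{p_i}\|V_i\|\to0$ on $\{t<0\}$;
\item there is a blow-up $f\ne0$ of growth $N+1$ such that $\lambda_{T,a_i,\theta r_i}\to\lambda_{f,\theta}$ for every $\theta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $V_i$ flattens to $Q\,T_0$. The $L^2(\|V_i\|\weight\bP_R)$ norms on $\mathcal P_N(T)$ converge to a norm. Hence $\eps_i\to0$, and $p_i$ tends to the linear map with graph $T_0$.

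Let $p_{i,R}$ be the minimiser on $\bP_R$. For dyadic $R\ge1$ and large $i$, the growth condition gives $|p_{i,2R}-p_{i,R}|\le CR^{N+1/2}\eps_i$ on $\bP_R$. This difference has degree at most $N$. So it is at most $CR^{1/2}\tilde R^N\eps_i$ on $\bP_{\tilde R}$ for $\tilde R\ge R$. Summing, we get
\begin{equation}\label{eq:growth}
\textstyle\limsup_i\eps_i^{-2}R^{-k-2}\int_{\bP_R}|w_{p_i}|^2d\|V_i\|\le CR^{2N+1}\qquad(R\ge1).
\end{equation}

The function $\det(I+Dp_i^\top Dp_i)\,\mathcal Dp_i$ is a polynomial of bounded degree. Let $d_i$ be its norm, and put $\eps_i'=\eps_i+d_i$. By \ref{lem:height}, Lemma \ref{lem:mean} applies with $\eps'_i$ and a polynomial $\psi$. Its limit $\bar w$ has the growth \eqref{eq:growth}. By the Liouville theorem for ancient caloric functions, $\bar w\in\mathcal P_N(T)$. By the minimality of $p_i$, $\bar w$ is orthogonal to $\mathcal P_N(T)$ on $\bP_1$. So $\bar w=0$, hence $\psi=0$, and hence $d_i=o(\eps_i)$. This proves (a). With \ref{lem:height} it also gives the bound \ref{def:bu}(c), with $d=N+1$.

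Since $0\in\spt\|V_i\|$, we may assume $p_i(0)/\eps_i\to c$. Subtract $p_i(0)$ from $p_i$, and rotate so that the tangent plane of the graph at the origin is $\R^k$. By \eqref{eq:A} we obtain a blow-up sequence. Let $f$ be its blow-up. The distance to the translated graph is $|T_0^\perp(w_{p_i}+p_i(0))|+o(\eps_i)$. By (a) and Jensen's inequality, $f^2\ge Q|T_0^\perp c|^2$. So $c=0$ by \ref{prop:limit}(a), and the translation does not affect the limit.

The functions $w_{p_i}/\eps_i$ are bounded and have norm one on $\bP_1$, so $f\ne0$. Finally, $p_{i,\theta}-p_i$ is the projection of $w_{p_i}$ onto $\mathcal P_N(T)$ in $L^2(\|V_i\|\weight\bP_\theta)$. It is $o(\eps_i)$ by (a), which gives (b).
\end{proof}

Call a subset of a ball of radius $r$ \emph{$\theta$-thin} if it lies within $\theta r$ of $\R\times L$, for some affine subspace $L\subset\R^n$ of dimension $k-1$.

\begin{lemma}\label{lem:thin}
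Let $\theta>0$. The following subsets of $A$ are $\theta$-thin in every ball of radius $r$.
\begin{enumerate}[label=(\alph*)]
\item The points at which $r$ is $(\eta,T)$-conical, if $\eta$ is small depending on $\theta$ and $N$.
\item The points at which $r$ is $\eta_2$-pinched but not $\eta_1$-flat, if $\eta_2$ is small depending on $\theta$ and $\eta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A set that is not $\theta$-thin contains $k+1$ points, each of whose spatial positions is at least $\theta r$ from the affine span of the preceding ones. Suppose a statement fails with $\eta$, or $\eta_2$, tending to zero. After rescaling, these points converge to $a_0,\dots,a_k$, with affinely independent spatial positions.

(a) Apply \ref{lem:compact} at each point. We get $p_{i,j}$, $\eps_{i,j}$, and a nonzero blow-up $f_j$, homogeneous about $a_j$. The limiting affine planes coincide, as one sees at early times. Let $\eps_i=\max_j\eps_{i,j}$ and $c_j=\lim\eps_{i,j}/\eps_i$. By \ref{lem:compact}(a), the polynomials $(p_{i,j}-p_{i,0})/\eps_i$ are bounded and tend to zero. So $c_jf_j=c_0f_0$ on the common domain. No $f_j$ vanishes identically at early times, and some $c_j$ equals one. Hence every $c_j$ is positive. By \ref{lem:split}, $f_0$ is independent of $x$. Being homogeneous, it contradicts \ref{prop:limit}(c).

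(b) By \ref{p:limits} and \ref{lem:split}, the limit flow is invariant along a $k$-plane $T_0$ for $t<t_{a_0}$. Almost all of these slices are then unions of planes parallel to $T_0$. The self-shrinker equation leaves only the plane through $z_{a_0}$. Its multiplicity is an integer, equal to $Q$ by \eqref{eq:A}. So the scale is eventually $\eta_1$-flat at the first point, a contradiction.
\end{proof}

\subsection{The Covering Estimate}

\begin{para}\label{p:norm}
For each $N$ there are $\eta_N>0$ and $C_N$ with the following property. Let $a\in A$ and $r\le\eta_N$. Suppose $\M\cap\bP(a,r)$ lies within $6\eta_Nr$ of $\R\times(z_a+T_0)$. Then for $\|T-T_0\|\le1/2$ and $p\in\mathcal P_N(T)$,
\begin{equation}\label{eq:equiv}
\textstyle\sup_{\bP(a,r)}|p|^2\le C_Nr^{-k-2}\int_{\bP(a,r)}|p|^2\,d\|V\| .
\end{equation}
Moreover, any two such planes $T_0$ are within $1/8$ of each other.

To see this, consider a limit of rescalings with $\eta_N\to0$. Inside $\bP_1$ it is supported in $\R\times T_0$, and it is nonzero by \eqref{eq:density}. By the constancy theorem, almost every slice is a multiple of the full disc. Both claims follow by compactness. We take $\eta_N$ decreasing in $N$, and smaller than a dimensional constant.
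\end{para}

\begin{definition}
Let $l\ge2$ and $r\le\eta_N$. We call $a\in A$ \emph{$(N,l)$-approximable at scale $r$}, with plane $T_0$, if the following holds. For every $T\in\mathcal T$ with $\|T-T_0\|\le1/2$ there is $p\in\mathcal P_N(T)$ such that
\[ |w_p|\le r^l\ \text{ on }\M\cap\bP(a,r),\qquad\Lip(p-\ell)\le\eta_N\ \text{ on }\bP(a,r). \]
Here $\ell$ is the affine map over $T$ with graph $z_a+T_0$. In this case $\M\cap\bP(a,r)$ lies within $3\eta_Nr$ of $\R\times(z_a+T_0)$.
\end{definition}

\begin{proposition}\label{prop:cover}
For each $l\ge2$ and every sufficiently large $N$, there is $C$ with the following property. For all small dyadic $r$, the set of points of $A$ that are not $(N,l)$-approximable at scale $r$ is covered by $Cr^{-(k+1+1/l)}$ balls of radius $r$. Each of its time slices is covered by $Cr^{-(k-1+1/l)}$ balls of radius $r$.
\end{proposition}

\begin{proof}
Put $l'=(k+4)(l+1)$. A large integer $B$ and a small $\beta>0$, depending only on $n,k,l$, will be fixed in Step 3. Let $N\ge\#\mathcal T\,l'/\beta$. We choose the other constants in the following order.
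\begin{itemize}
\item Take $\eta$ from \ref{lem:thin}(a), with $\theta=2^{-B}$.
\item Take $n_0$ from \ref{lem:freq} for $\eta$ and $d=N+1$, and an integer $L\ge2\#\mathcal T\,n_0/\beta$.
\item Take $\eta_1\le\eta$ small enough for Step 1 and for the following property. If $r'$ is $(\eta_1,T)$-controlled at $a$, then $\mathbf d(\lambda_{T,a,2^{-j}r'},\mathcal C_{N+1})\le\eta$ for all but $n_0$ of the indices $0\le j<L$. This is possible by \ref{lem:compact} and \ref{lem:freq}.
\item Take $\eta_2\le\eta_1$ from \ref{lem:thin}(b), with $\theta=2^{-B}$.
\end{itemize}
Let $r=2^{-M}$, and suppose $a$ is not approximable at scale $r$.

\emph{Step 1. If $r'\ge2r$ is $\eta_1$-flat at $a$ with plane $T_0$, then $E_T(a,r')\ge r^{l'}$ for some $T\in\mathcal T$ with $\|T-T_0\|\le1/2$.}

Suppose not. Let $T$ be any such plane, and let $p$ be the minimiser at scale $r'$. For small $\eta_1$, the set $\M\cap\bP(a,r')$ is as close to $z_a+T_0$ as we wish, relative to $r'$. Since $p-\ell$ is the $L^2$ projection of $w_\ell$, \eqref{eq:equiv} gives $\Lip(p-\ell)\le\eta_N$ on $\bP(a,r')$. So $w_p$ has bounded Lipschitz constant there. By \eqref{eq:density}, for $b\in\M\cap\bP(a,r)$,
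\[ c\,|w_p(b)|^2\min\{r,|w_p(b)|\}^{k+2}\le E_T(a,r')<r^{l'} . \]
Hence $|w_p(b)|\le Cr^{l+1}\le r^l$. So $a$ is approximable at scale $r$, a contradiction.

\emph{Step 2. For all but $\beta M+C$ of the indices $0\le j\le M$, the scale $2^{-j}$ is either $(\eta,T)$-conical at $a$ for some $T$, or $\eta_2$-pinched and not $\eta_1$-flat.}

By monotonicity, only boundedly many scales are not $\eta_2$-pinched. It remains to count the $\eta_1$-flat scales that are not conical.

Fix $T$. Consider the indices $j\le M$, beyond a fixed initial one, for which $u_j=-\log_2E_T(a,2^{-j})\le l'M$. On this range $u_j$ is nonnegative and nondecreasing. Call $j$ \emph{steep} if $u_j-u_{j'}>(k+3+2N)(j-j')$ for some $j'<j$ in the range. Starting from the largest steep index, we can cover the steep indices by disjoint intervals $(j',j]$ of this kind. So there are at most $l'M/2N$ of them. By Step 1, apart from $\beta M/2+C$ indices, every $\eta_1$-flat scale is $(\eta_1,T)$-controlled for some $T$.

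For fixed $T$, cover the controlled indices by at most $M/L+1$ disjoint blocks of length $L$, each beginning at a controlled index. In each block, at most $n_0$ controlled scales fail to be $(\eta,T)$-conical. Summing over $T$ removes at most $\beta M/2+C$ further indices.

\emph{Step 3.} Give each multiple $j\le M$ of $B$ a label. The label is a plane $T$ if the first alternative of Step 2 holds with $T$. Otherwise it is ``non-flat'' if the second alternative holds, and ``bad'' if neither does. There are at most $(\#\mathcal T+2)^{M/B+1}$ sequences of labels.

Fix one sequence, and cover the points having it inductively. By \ref{lem:thin}, if the label of $j$ is not bad, a ball of radius $2^{-j}$ can be replaced by $C(n)2^{B(k+1)}$ balls of radius $2^{-j-B}$. If it is bad, $C(n)2^{B(n+2)}$ balls suffice. The total number of balls of radius $r$ is at most
\[ C\,C_1^{M/B}\,2^{(k+1)M}\,2^{B(n+2)\beta M},\qquad C_1=C_1(n,k). \]
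Choose $B$ with $C_1^{1/B}\le2^{1/(2l)}$, and then $\beta$ with $B(n+2)\beta\le1/(2l)$. Within one time slice, a thin set needs only $C(n)2^{B(k-1)}$ balls. This gives the second claim.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
It suffices to treat the set $A$.

\emph{The exceptional set.} For $l\ge2$ choose $N_l$ and $C_l$ by \ref{prop:cover}, with $N_l$ increasing. Let $A(l,r)$ be the set covered there. Choose small decreasing dyadic numbers $r_l$ with $\sum_{r\le r_l}C_lr^{1/l}\le2^{-l}$. Here and in the next two steps, $r$ is dyadic. Put
\[ \Sigma_A=\bigcap_{l_0}\ \bigcup_{l\ge l_0}\ \bigcup_{r\le r_l}A(l,r). \]
If $s\ge k+1+2/l_0$, the covering balls for $l\ge l_0$ satisfy $\sum r^s\le2^{1-l_0}$. Hence $\Sigma_A$ has dimension at most $k+1$. In the same way, each of its slices has dimension at most $k-1$.

\emph{A fixed base plane.} Let $a\in A\setminus\Sigma_A$. For some $l_0$, the point $a$ is $(N_l,l)$-approximable at every scale $r\le r_l$, for all $l\ge l_0$. Let $T_0(r)$ be the planes for $l=l_0$, and choose $T\in\mathcal T$ within $1/10$ of $T_0(r_{l_0})$. We claim that $\|T_0(r)-T\|\le1/4$ for all $r\le r_{l_0}$.

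Suppose this holds down to scale $r$. By \ref{p:norm}, $\|T_0(r/2)-T\|\le1/2$. So approximating polynomials $p_{r'}$ over $T$ exist for $r/2\le r'\le r_{l_0}$. By \eqref{eq:equiv}, $|Dp_{r'}(a)-Dp_{r'/2}(a)|\le C(l_0)r'$. Summing gives
\[ \|T_0(r/2)-T_0(r_{l_0})\|\le C(n)\eta_{N_{l_0}}+C(l_0)r_{l_0}\le1/10, \]
as $\eta_N$ and $r_l$ were chosen small. This proves the claim.

By \ref{p:norm}, the planes for $l>l_0$ are then within $1/2$ of $T$. So for all $l\ge l_0$ and $r\le r_l$, we have approximating polynomials $p^l_{a,r}$ over the same plane $T$.

\emph{The graphs.} Split $A\setminus\Sigma_A$ into countably many sets $A'$, on each of which $l_0$ and $T$ are fixed and the diameter is at most $r_{l_0}/4$. Write $\bar a=(t_a,Tz_a)$. Given distinct $a,b\in A'$ with $t_b\le t_a$, take $r$ with $2\|a-b\|\le r<4\|a-b\|$. Then $\bP(b,r/2)\subset\bP(a,r)$. Flatness at $a$ gives
\begin{equation}\label{eq:cone}
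|T^\perp(z_a-z_b)|\le\tfrac12\|a-b\| .
\end{equation}
So $a\mapsto\bar a$ is injective on $A'$, and $r^2\le C|\bar a-\bar b|$ in the Euclidean norm.

Let $\alpha$ be a multi-index in $(t,x)$, of ordinary length $|\alpha|$. Suppose $a,b\in A'$ are possibly equal, $l'\ge l$, $r\le r_{l'}$, and $\bP(b,r/2)\subset\bP(a,r)$. Then \eqref{eq:equiv} gives
\begin{equation}\label{eq:compat}
|\partial^\alpha(p^l_{a,r}-p^{l'}_{b,r/2})|\le C(l')\,r^{l-2|\alpha|}\quad\text{on }\bP(a,r).
\end{equation}
Take $b=a$ and sum over scales. For $2|\alpha|<l$, the derivatives $\partial^\alpha p^l_{a,r}$ are then bounded on $\bP(a,r)$, uniformly in $a$ and $r$. The limit $g_\alpha(\bar a)=\lim_{r\to0}\partial^\alpha p^l_{a,r}(\bar a)$ exists and is independent of $l$. It is attained with error $Cr^{l-2|\alpha|}$, and $g_0(\bar a)=T^\perp z_a$.

Fix $j$, and take $l\ge2j+3$. For nearby distinct $a,b\in A'$, choose $r$ as before \eqref{eq:cone}. By \eqref{eq:compat}, for $|\alpha|\le j$, the derivative $\partial^\alpha p^l_{a,r}$ differs from $g_\alpha$ by at most $C|\bar a-\bar b|^{j+1-|\alpha|}$, both at $\bar a$ and at $\bar b$. Taylor's formula for $p^l_{a,r}$ now gives Whitney's compatibility conditions of order $j$, with uniform constants. They extend to the closure of $\{\bar a:a\in A'\}$. Whitney's extension theorem \cite{Whit} yields $g\in C^\infty(\R\times T,T^\perp)$ with $\partial^\alpha g(\bar a)=g_\alpha(\bar a)$ for all $\alpha$ and all $a\in A'$. Its graph contains $A'$.

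\emph{Contact.} Fix $a\in A'$. Comparing the Taylor expansions of $g$ and $p^l_{a,r}$ at $\bar a$ gives
\begin{equation}\label{eq:back}
\sup\{|w_g(b)|:b\in\M\cap\bP(a,r)\}=O(r^j)\quad\text{for every }j .
\end{equation}
So for negative times, every tangent flow at $a$ is supported in the plane $P_g(a)$. By the constancy theorem, \ref{p:limits} and \eqref{eq:A}, its multiplicity there is $\Theta(V,a)=Q$.

Suppose the Taylor series of $\mathcal Dg$ at $\bar a$ had a first nonzero term $\psi$, of parabolic degree $j$. Apply \ref{lem:mean} to the rescalings about $a$ at scales $r_i\to0$, with $\eps_i=r_i^{j+1}$. By \eqref{eq:back}, $\bar w=0$. So $\psi=0$, a contradiction. Hence $\mathcal Dg$ vanishes to infinite order at $\bar a$.

Finally let $b\in\M$, with $t_b>t_a$ and $r=\|b-a\|$ small. Let $d_r$ be the supremum of $|\mathcal Dg|$ over the ball of radius $2\sqrt r$ about $a$. By \eqref{eq:sub}, the function $u=\exp(-C(t-t_a))(|w_g|^2+d_r^2)$ satisfies $L_Su\le0$ on this ball. Multiply $u$ by a spatial cutoff, equal to one on $\mathbf B(z_a,\sqrt r)$ and supported in $\mathbf B(z_a,2\sqrt r)$. Apply \ref{p:mono} with $\Phi_b$, starting at time $t_a-r^2$. This gives
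\[ u(b)\le C\sup\{u:\M\cap\bP(a,2\sqrt r)\}+C\exp(-c/r). \]
The right side is $O(r^j)$ for every $j$, which completes (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(i) Let $a\in A'$, as above. By \textbf{Theorem \ref{thm:A}}(ii), every tangent flow at $a$ is supported in $\R\times P_g(a)$. By the constancy theorem and \eqref{eq:brakke}, its multiplicity is a nonincreasing integer function $\theta(t)$. This equals $Q$ for $t<0$. Let $Q'$ be the largest value of $\theta(0+)$ among all tangent flows at $a$.

Choose a test function $\phi\ge0$, supported in $\{1<t<2\}$, with integral one over $\R\times P_g(a)$. Put $u(r)=\|V^{a;r}\|(\phi)$. Then $\limsup_{r\downarrow0}u(r)=Q'$. A tangent flow that gives $\phi$ an integral of at least $Q'-\frac12$ has $\theta=Q'$ on $(0,1)$. By compactness, for small $r$,
\[ u(r)>Q'-\tfrac12\quad\text{implies}\quad u>Q'-\tfrac12\ \text{ on }[r/4,r/2]. \]
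Iterating, we get $u(r)>Q'-\frac12$ for all small $r$. So every tangent flow has $\theta=Q'$ on $(0,\infty)$.

(ii) Suppose $Q'<Q$. By upper semicontinuity of $\Theta$, no point $b\in A'\setminus\{a\}$ near $a$ satisfies $t_b-t_a\ge|z_b-z_a|^2$. So the points of $A'$ with $Q'<Q$ split into countably many sets on which $|t_a-t_b|\le|z_a-z_b|^2$. On these sets \eqref{eq:cone} gives $\|a-b\|\le2|T(z_a-z_b)|$, so they have dimension at most $k$. If $Q'=Q$, the last sentence of \ref{p:brakke} shows that the rescalings of $\mu(t_a)$ converge to $Q\,\mathscr H^k\weight P_g(a)$.

(iii) The limit $\mu^-=\lim_{s\uparrow t}\mu(s)$ exists by \ref{p:brakke}. By \eqref{eq:density}, $\mu^-\le C\mathscr H^k\weight\M_t$. The smooth submanifolds $\Gamma^j_t$ cover $\mathscr H^k$ almost all of $\M_t$. At points of $\M_t\setminus\Sigma_t$, part (i) and \ref{p:brakke} bound the upper density of $\mu^-$ by $\Theta(V,t,\cdot)$. This gives one inequality.

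For the other, let $E\subset\Gamma^j_t\cap\M_t$ be compact, with $\Theta(V,t,\cdot)\ge Q$ on $E$. Let $\phi\ge0$ be a cutoff equal to one near $E$. By \ref{p:mono}, as $s\uparrow t$,
\[ \textstyle Q\le\int\phi\,\Phi_{(t,z)}\,d\mu(s)+o(1)\quad\text{uniformly in }z\in E . \]
Since $\Gamma^j_t$ is smooth, $\int_E\Phi_{(t,z)}(s,z')\,d\mathscr H^k_z\le1+o(1)$ uniformly in $z'$. Integrating over $E$ gives $Q\mathscr H^k(E)\le\mu^-(\phi)$. Let $\phi$ decrease to the indicator function of $E$.
\end{proof}

\section{A Singular Set of Positive Measure}\label{sec:example}

The construction is a nonlinear version of Tychonoff's example. Solving a parabolic equation sideways from Gevrey data is a classical method; see \cite{LR} and the references there.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $K\subset\R$ be compact and nowhere dense, with positive measure. Put $\gamma=0$ on $K$. On each component $(t_1,t_2)$ of $\R\setminus K$ put
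\[ \gamma(t)=\exp(-1/(t-t_1))\exp(-1/(t_2-t)), \]
omitting a factor with an infinite endpoint. Then $\gamma$ is smooth, vanishes to infinite order on $K$, and satisfies $\sup|\gamma^{(l)}|\le C^{l+1}(2l)!$.

We solve the curve shortening equation
\[ u_{xx}=u_t(1+u_x^2),\qquad u(t,0)=\gamma(t),\quad u_x(t,0)=0, \]
by a series $u=\sum_ju_j(t)x^j$. The equation determines each $u_j$ as a polynomial in $\gamma$ and its derivatives, with nonnegative coefficients and no constant term.

For a function $\phi(t)$, define the formal series $[\phi]=\sum_l\sup|\phi^{(l)}|\,s^{2l}/(2l)!$. Then $[\phi']=\partial_s^2[\phi]$. Since $\binom li\le\binom{2l}{2i}$, the series $[\phi\psi]$ is majorised by $[\phi][\psi]$. By induction on $j$, the series $\sum_j[u_j]x^j$ is majorised by the power series solution of
\[ W_{xx}=W_{ss}(1+W_x^2),\qquad W(s,0)=[\gamma](s),\quad W_x(s,0)=0 . \]
As $[\gamma]$ converges near $0$, so does $W$, by the Cauchy--Kovalevskaya theorem. Hence, for some $x_0>0$, $u$ is a smooth solution on $\R\times(-x_0,x_0)$, analytic in $x$. For $t\in K$ we have $u(t,\cdot)\equiv0$. For $t\notin K$ the zeros of $u(t,\cdot)$ are isolated.

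Let $U=(-x_0,x_0)\times\R^{n-1}$. Let $\mu(t)$ be the sum of the area measures of the graphs of $u(t,x_1)\mathbf e_n$ and $-u(t,x_1)\mathbf e_n$ over $U\cap\R^k$. This is a Brakke flow, and the set $Z=K\times(U\cap\R^k)$ has positive $\|V\|$ measure. Both space-time graphs pass through every point of $Z$. Since $K$ is nowhere dense, they do not agree on any neighbourhood of such a point. Their union is therefore not a smooth graph near it.
\end{proof}

\end{document}
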